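# Rational polynomials in two variables: classification and the Jacobian conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** A polynomial in ℂ[x,y] is rational if its general fibre is an irreducible curve of genus zero. We classify all rational polynomials: their Newton trees are generated by three explicit moves, and every such tree, with every choice of Puiseux coefficients, comes from exactly one pencil. We also prove that a plane Keller map is invertible as soon as one of its components is rational.

## 1. Introduction

Rational polynomials are also called *field generators*, since they are the f with ℂ(x,y) = ℂ(f,T) for some T. Extend f to a morphism X → ℙ¹ on a smooth compactification of ℂ². A *dicritical* is a boundary curve on which f is nonconstant. Its *degree* is the degree of f on it.

### Classification

Three families of rational polynomials have been described:

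- those of simple type, whose dicriticals all have degree one (Miyanishi–Sugie [MS], Neumann–Norbury [NN2], Cassou-Noguès–Daigle [CD1]);
- those with a ℂ\*-fibre (Kaliman [K]);
- a class of quasi-simple type (Sasao [S]).

The problem of classifying the Newton trees of all rational polynomials is posed in [CD1]. The strongest general result I know is in [CD2]. It shows that these trees have the shape of a single "comb" and describes them partially. It does not decide which trees come from polynomials.

Call f *standard of bidegree (m,n)*, with m,n ≥ 1, if xᵐyⁿ occurs in f and every monomial xⁱyʲ of f has i ≤ m and j ≤ n. Russell proved that every rational polynomial becomes either x or a standard polynomial after an automorphism of ℂ² ([R1, 3.7 and 4.5]; see also [CD3]). So it suffices to classify the standard ones.

Section 2 attaches to a standard f a diagram 𝒟(f), which is its Newton tree together with its Puiseux coefficients. It also defines, by explicit generating rules, a class of diagrams that we call *combs*, borrowing the word from [CD2].

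**Theorem A.** *The map f ↦ 𝒟(f) is a bijection from standard rational polynomials, taken modulo f ↦ λf+λ′ with λ ≠ 0, onto the set of combs. The polynomial is recovered from its comb by solving an explicit linear system. Any automorphism of ℂ² carrying one standard polynomial to another is a composite of a translation, a diagonal linear map and possibly the exchange of x and y.*

### The Jacobian conjecture

A *Keller map* is a polynomial map with nonzero constant Jacobian determinant. Alpöge found a non-invertible one in dimension three in July 2026 (see [E]). The plane case remains open. For a plane Keller map (P,Q) with P rational, invertibility was known under each of the following extra hypotheses:

- All fibres of P are irreducible (Razar [Ra]). Such a P is already a coordinate [NN1].
- P is of simple type (Lê [L]).
- Q is also rational (Nguyen Van Chau [C2]).

Chau [C2, §5] asks whether the rationality of P alone suffices. It does.

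**Theorem B.** *Let (P,Q): ℂ² → ℂ² be a Keller map. If P is rational, then (P,Q) is an automorphism. The same conclusion holds if the algebra ℂ[P,Q] contains any rational polynomial.*

This is special to the plane: the rational polynomial x+x²y is a component of a non-invertible Keller map of ℂ³ [E].

The first assertion of Theorem B is claimed in the preprint [As], but the argument there is not valid. To discard its essential case, labelled (\*\*\*), it applies a linear change of variables to one polynomial of the pair and not to the other. The Jacobian condition is then no longer available.

Our proof rests on a bound that holds in every genus.

**Theorem C.** *Let (P,Q) be a plane Keller map. Let g be the genus of the general fibre of P, and let ℓ be the number of distinct poles of Q on the smooth completion of that fibre. Put a = deg P / gcd(deg P, deg Q). Then every fibre of P has at most ℓ irreducible components, and*

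$$(a-1)(\ell-2)\le 2g.$$

The first statement is implicit in [C2]. That paper also announces, without proof, that a counterexample with g = 0 would have ℓ = 2. We exclude this case by a residue argument. We do not settle the Jacobian conjecture for g ≥ 1.

Theorems B and C do not depend on Theorem A.

## 2. Diagrams and combs

### 2.1. Diagrams

A *diagram* is a finite tree with a distinguished *central edge*, whose midpoint is the *centre*. Edges are oriented away from the centre. The two halves of the central edge are labelled (m,n) and (n,m), with m,n ≥ 1. Every other edge has one label (α,β), with α ≥ 1 and β ≥ 0.

An edge or half-edge labelled (α,β) ends in a *leaf* or in a *vertex*. A vertex carries:

- coprime integers d ≥ 1 and r ≥ 0 such that its *weight* N = dα − rβ is positive;
- a nonempty set of distinct numbers c₁,…,c_t ∈ ℂ\*, with multiplicities μᵢ ≥ 1 whose sum μ satisfies dμ ≤ β.

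The outgoing edges of the vertex are:

- one *straight edge*, labelled (α − rμ, β − dμ);
- one *side edge* for each cᵢ, labelled (N, μᵢ).

The *slope* r/d must exceed the slope of the preceding vertex if the incoming edge is straight. It must be positive if the incoming edge is a side edge.

The *content* γ(e) of an edge is the gcd of its label. The weight of a leaf is the content of its edge. A leaf is a *dead end* if its edge has β = 0, and is *dicritical* otherwise. A *node* is a vertex or a leaf. We write N_v for its weight and val v for its valency.

From an incoming edge to an outgoing edge, (β,α) decreases lexicographically, except possibly at a vertex of slope zero. Slope zero occurs only next to the centre. Hence, for given (m,n), there are finitely many diagrams apart from the choice of the cᵢ.

### 2.2. The diagram of a polynomial

Let f be standard of bidegree (m,n). We run Newton's algorithm in the two charts (u,z) = (1/x, y) and (u,z) = (1/y, x), one for each half of the central edge.

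In a chart, f lies in ℂ[u^{±1},z]. For each slope r/d, give u^{−i}z^j the weight di − rj. The vertices are the slopes at which the top-weight part of f has positive weight and is not a monomial. They are joined, in increasing order, by straight edges. Slope zero is considered only in the two initial charts.

At a vertex with incoming label (α,β), the top-weight part is

$$\text{const}\cdot u^{-(\alpha-r\mu)}z^{\beta-d\mu}\prod_i (z^du^{-r}-c_i)^{\mu_i}.$$

This defines the cᵢ and μᵢ. Let d′, r′ be the integers with dr′ − rd′ = 1 and 0 ≤ d′ < d. For each cᵢ define a new chart by

$$u=c_i^{d'}u_1^d,\qquad z=u_1^r(c_i^{r'}+z_1).\tag{1}$$

In this chart, the top-weight part for small positive slopes is a multiple of u₁^{−N}z₁^{μᵢ}. This is the label of the side edge, and we continue from there.

The process terminates by §2.1 and gives a diagram 𝒟(f). Only terms of positive weight are used, so 𝒟(λf+λ′) = 𝒟(f).

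### 2.3. Combs

Choose coprime positive integers m₀, n₀. Label the halves of the central edge (m₀,n₀) and (n₀,m₀), and call both *active*. To each active edge, labelled (α,β), apply one of three moves, respecting the slope condition of §2.1.

- **Stop.** End the edge in a leaf.
- **Plain vertex.** Attach a vertex as in §2.1. Its *index* is ν = dα − rβ.
- **Fork.** Choose (d,r) with dα − rβ = 1, and choose any *index* ν ≥ 2. Attach a vertex of slope r/d as if the incoming label were (να,νβ).

There are two rules.

1. If ν ≥ 2, then exactly one outgoing edge of a plain vertex has content 1, and exactly two outgoing edges of a fork have content 1. All other outgoing edges have content ν and end in leaves. At every vertex, the outgoing edges of content 1 become active.
2. All forks lie on a single path starting at the centre.

Finally, let G be the product of the indices of all forks. Multiply the label of each edge by G divided by the product of the indices of the forks that precede it. Rescale the multiplicities at each vertex by the same factor as its outgoing edges. The resulting diagram is a **comb**.

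The cᵢ are subject to no equations. Theorem A therefore shows that the pencils with given numerical data form an irreducible family, parametrized by configurations of points in ℂ\*.

## 3. A counting lemma

The following is a combinatorial form of A'Campo's formula for the monodromy [AC].

**Lemma 1.** *Let 𝒯 be a finite tree with positive integers N_v on its nodes and γ(e) on its edges, where γ(e) divides the numbers at both ends of e. Let 𝒯_k consist of the nodes and edges whose numbers are divisible by k. An* exit *at a node v of 𝒯_k is an edge at v that is not in 𝒯_k.*

*Suppose that, for every k ≥ 2, we have 𝒯_k ≠ 𝒯 and no node has exactly one exit. For a component S of 𝒯_k, let ex(S) be the total number of exits at its nodes. Then ex(S) ≥ 2 for k ≥ 2, and*

$$2+\sum_v N_v(\operatorname{val}v-2)=\sum_{k\ge2}\varphi(k)\sum_{S\subset \mathcal T_k}(\operatorname{ex}(S)-2),\tag{2}$$

*where φ is Euler's function.*

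*Proof.* A proper subtree S has an exit, hence at least two. Since S is a tree, Σ_{v∈S}(val v − 2) = ex(S) − 2. Now substitute N_v = Σ_{k|N_v} φ(k). The term k = 1 contributes −2. ∎

Suppose that F = Σ N_E E is an effective divisor on a smooth projective surface, supported on a normal crossing tree of smooth rational curves. Suppose also that F·E = 0 for each component E. Then −N_E E² is the sum of the neighbouring coefficients, so adjunction gives

$$K\cdot F=\sum_E N_E(\operatorname{val}E-2).\tag{3}$$

## 4. Proof of Theorem A

### 4.1. The surface of a diagram

**Lemma 2.** *For every diagram 𝒟 there are a smooth compactification X of ℂ² and an effective divisor F at infinity with the following properties.*

(a) *The support of F is a normal crossing tree of smooth rational curves, and F·E = 0 for each of them.*

(b) *K·F = Σ_v N_v(val v − 2), summed over the nodes of 𝒟. A common divisor of all contents divides all coefficients of F.*

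(c) *The boundary curves E with F·E > 0 correspond to the dicritical leaves, and F·E is the weight of the leaf.*

(d) *A polynomial has polar divisor F if and only if it is standard with diagram 𝒟.*

*Proof.* Start with ℙ¹×ℙ¹. Blow up (∞,∞) and give the exceptional curve the coefficient m+n.

To each chart belongs an initial edge (a central half-edge or a side edge) and the straight edges that follow it. If their labels are (α_j,β_j), put

$$h(d,r)=\max\bigl(0,\ \max_j(d\alpha_j-r\beta_j)\bigr)\qquad(d,r\ge0).$$

Inside the quadrant, h breaks exactly at the slopes of the vertices, and at the slope α/β if the last label (α,β) has β > 0.

Choose a regular subdivision of the quadrant that contains these rays and has a ray strictly inside each cone of linearity. Perform the corresponding toric blow-ups at the origin of the chart. Each ray (d,r) ≠ (0,1) gives a boundary curve along which u and z have orders d and r. Give that curve the coefficient h(d,r).

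Along the curve of a vertex there are toric coordinates (w,s) with u = w^d s^{d′} and z = w^r s^{r′}. In them, substitution (1) reads

$$s=c_i(1+z_1/c_i^{r'})^d,\qquad w=u_1(1+z_1/c_i^{r'})^{-d'}.$$

So (u₁,z₁) are local analytic coordinates at the point s = cᵢ of that curve. Repeat the construction at each such point. All steps are point blow-ups at infinity. This defines X and F.

(a) Let ρ be the ray of E, with neighbours ρ₋ and ρ₊. In the initial charts, the curve over (∞,∞) plays the role of the ray (1,−1). Before the blow-ups at the cᵢ, we have ρ₋+ρ₊ = −E²ρ. Hence F·E = 0 where h is linear.

At a vertex ρ = (d,r), the outgoing and incoming linear forms differ by (d₁,r₁) ↦ μ(r₁d − d₁r). This equals μ at ρ₊, so the intersection number at that stage is μ. If the first new ray in the chart at cᵢ is (j,1), the blow-ups there lower E² by j and create a neighbour with coefficient jN − μᵢ. They therefore change the intersection number by −μᵢ. The total is zero.

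(b), (c) At a dicritical leaf with label (α,β) and content γ, the function h reaches zero on the ray (β,α)/γ. By regularity, the preceding ray has coefficient γ. This proves (c). At a dead end (α,0), the last boundary ray has the form (1,j), and its coefficient is α = γ.

Thus the dual graph of F is a subdivision of 𝒟, with coefficient N_v at each node v. Formula (3) gives the first part of (b). The second part holds because each coefficient is an integer combination of the entries of a label.

(d) If 𝒟(f) = 𝒟, then h(d,r) is the maximum of 0 and the top weight of f. So F is the polar divisor of f.

Conversely, let f have polar divisor F. Its pole orders m, n and m+n on the first three boundary curves show that it is standard of bidegree (m,n). In any chart common to 𝒟 and 𝒟(f), the functions h agree, so the vertices and straight labels agree.

Suppose cᵢ is a root of multiplicity μ′ᵢ ≥ 0 of the top-weight part at a vertex. In the chart at cᵢ, the pole order for small slopes is dN − rμ′ᵢ. Hence μ′ᵢ = μᵢ. These multiplicities add up to μ, so there are no other roots. Induction gives 𝒟(f) = 𝒟. ∎

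### 4.2. Realization

Field generators were already constructed from numerical configurations at infinity by Russell [R2]. The next lemma is standard surface theory. It applies here because F is supported at infinity and is nef by construction.

**Lemma 3.** *Let X and F be as in Lemma 2, and suppose K·F = −2. Then the coefficients of F have gcd 1, and |F| is a base-point-free pencil with general member ℙ¹.*

*Proof.* If F = kF′, then F′² = 0, so K·F′ is even by adjunction. Thus k = 1.

The divisor F is nef and (K−F)·F < 0, so h²(F) = 0. Riemann–Roch gives h⁰(F) ≥ 2.

Let M be F minus the fixed part of |F|. Then M ≠ 0 and M² ≥ 0. Write M = Σ t_E N_E E with 0 ≤ t_E ≤ 1. Since F·E = 0 for each component,

$$M^2=-\sum_{\{E,E'\}\text{ adjacent}}N_EN_{E'}(t_E-t_{E'})^2 .$$

So all t_E are equal, and M = F because the coefficients of F have gcd 1. As F² = 0, the system has no base points and maps X onto a curve.

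The components of a general member are general fibres of the Stein factorization. They are smooth, numerically equivalent and of square zero. Since K·F = −2, adjunction shows that there is only one and that it is rational. Restriction to it gives h⁰(F) ≤ 2. ∎

If f is standard with diagram 𝒟, the closure of its general fibre is linearly equivalent to F, and is therefore disjoint from F. So f is a morphism on X. If f is rational, then K·F = −2.

Conversely, suppose K·F = −2. By Lemmas 3 and 2(d), the polynomials with diagram 𝒟 are exactly the nonconstant elements of the two-dimensional space H⁰(X,F), and they are rational.

The bijection in Theorem A therefore follows from the next proposition.

### 4.3. The diagrams of genus zero

**Proposition 4.** *A diagram satisfies Σ_v N_v(val v − 2) = −2 if and only if it is a comb.*

*Proof.* For a node v, let γ_v be the least content of an edge at v.

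*Combs satisfy the equation.* At a vertex of a comb, two edges have content γ_v and all the others have content N_v (possibly γ_v = N_v). Hence

$$N_v(\operatorname{val}v-2)=\sum_{e\ni v}\gamma(e)-2\gamma_v.$$

This also holds at a leaf.

Let v\* be the last fork, or an end of the central edge if there is no fork. Then γ_{v\*} = 1. For every other node v, the edge from v towards v\* has content γ_v, by rules 1 and 2. This matches the nodes v ≠ v\* bijectively with the edges. The total is therefore 2Σγ(e) − 2Σγ_v = −2.

*The equation forces a comb.* We proceed in four steps.

**Step 1: residues.** Consider a vertex of weight N with incoming label (α,β). Since gcd(d,r) = 1 and dα ≡ rβ mod N, there is an ε with (α,β) ≡ ε(r,d) mod N.

Assign the residue −ε to the incoming edge, ε−μ to the straight edge, and μᵢ to the side edges. These residues add up to zero mod N. The content of each edge is the gcd of N and its residue. Hence no vertex has exactly one exit, for any k. Leaves have no exits.

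By Lemmas 2(b) and 3, the contents have gcd 1. So Lemma 1 applies, and (2) gives:

> (∗) For every k ≥ 2, every component of 𝒯_k has exactly two exits.

Call an edge at a vertex V *full* if its content is N_V. By (∗) with k = N_V, the vertex has either no non-full edges or exactly two. In the second case their residues are opposite, so both have content γ_V.

Put ν_V = N_V/γ_V. Call V a fork if ν_V ≥ 2 and its incoming edge is full, and call it plain otherwise. The incoming edge of a plain vertex has content γ_V.

**Step 2: a full outgoing edge never ends in a plain vertex.** Suppose such an edge runs from V to a plain vertex W of slope r/d. Write its label as N_V(α,β). All multiplicities at W are divisible by γ_W = N_V, so d ≤ β.

Let (d₀,r₀) be the pair attached to V if the edge is straight, and (1,0) if it is a side edge. In both cases d₀α − r₀β = 1 and r₀/d₀ < r/d < α/β. Therefore

$$d=d_0(d\alpha-r\beta)+\beta(rd_0-r_0d)\ge d_0+\beta,$$

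a contradiction.

**Step 3: if ν_V ≥ 2, every full outgoing edge of V ends in a leaf.** Otherwise, by Step 2, it ends in a fork W, and N_W = N_V. For k = N_V, the vertices V and W lie in the same component of 𝒯_k, and each has two exits. This contradicts (∗).

Consequently, at any vertex V, every outgoing edge that leads to another vertex has content γ_V.

**Step 4: the forks lie on one path from the centre.** Suppose not. Among pairs of forks that are not on such a path, choose V, V′ at minimal distance. The path joining them contains the incoming edge of each. By minimality, it contains the incoming edge of no intermediate fork.

So at each intermediate vertex W, both edges of the path have content γ_W. All edges of the path then have the same content k = N_V = N_{V′} ≥ 2. This gives a component of 𝒯_k with at least four exits, contradicting (∗).

Now divide the data at each vertex V by γ_V. The result follows the moves and rules of §2.3. Every content is a multiple of γ_V for the last fork V, or of the central content if there is no fork. That number is therefore 1, so the original diagram is recovered by the rescaling of §2.3. ∎

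### 4.4. Equations and equivalence

Let 𝒟 be a comb with central label (m,n), and let f realize it. Consider the following linear conditions on a polynomial H:

- deg_x H ≤ m and deg_y H ≤ n;
- for each dicritical leaf, with label (α,β), the expansion of H in the chart of that leaf has no term u^{−i}z^j with βi > αj.

The second condition says that H has no pole along any dicritical. A solution is then regular on the general complete fibre of f, hence constant on it. So H ∈ ℂ[f], and the degree bound gives H ∈ ℂ+ℂf. Since f is itself a solution, this linear system determines the pencil.

Finally, let f and f′ = f∘(ψ₁,ψ₂) be standard, where (ψ₁,ψ₂) is an automorphism. Then

$$\deg f' = m\deg\psi_1+n\deg\psi_2\ge\deg f.$$

By symmetry equality holds, so ψ₁ and ψ₂ are affine. Comparing leading forms shows that the linear part preserves or exchanges the axes. This proves Theorem A. ∎

### 4.5. Examples

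**Simple type.** Suppose all dicriticals have degree one. Then there is no fork, since G divides all dicritical degrees on the side of the centre without forks.

A plain vertex of index at least 2 must have a single side edge and a full dead end, which forces d = 1. Such a vertex only records a Puiseux coefficient. By Step 2, only leaves follow a vertex of index 1. So each side has at most one essential vertex. The cases of zero, one and two such vertices are the three cases of [CD1].

**Two dicriticals.** Let q ≥ 2 and p = 1+jq, where j ≥ 1 and gcd(j,q) = 1. Choose positive α and r with pα − rq² = 1. Start from the central label (α,q²), and stop on the opposite half.

1. Attach a fork of index p and slope r/p, with one root of multiplicity q². The outgoing labels are (1,0) and (p,q²).
2. On the second of these, attach a plain vertex of slope j/q, with one root of multiplicity q. Its index is q, and the outgoing labels are (1,0) and (q,q).

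We obtain rational polynomials of bidegree (pα,pq²) with exactly two dicriticals, of degrees p and q. For (p,q,α) = (3,2,3), these are the numerical data of Russell's bad field generator of degree 21 [R2].

## 5. The poles of a Jacobian mate

Let (P,Q) be a Keller map and put ω = dP∧dQ, a constant multiple of dx∧dy.

Construct X from ℙ² by successively blowing up base points of the pencils of P and Q, and no other points, until both are morphisms. The boundary D is a tree rooted at the strict transform L of the line at infinity. Write V ≤ E if V lies on the path from L to E. If W is a child of V, the *branch* B_W is the set of components E ≥ W.

Add general constants to P and Q. The closures C of {P=0} and C′ of {Q=0} are then general fibres. They meet D transversally at distinct smooth points of D. Every point that was blown up lies on the strict transform of C or C′.

For a component E of D, define:

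- p_E, q_E ≥ 0, the pole orders of P and Q along E;
- b_E ≥ 1, the coefficient of E in the total transform of the line at infinity;
- A_E = 1 + ord_E ω;
- δ_E = A_E + p_E + q_E.

The numbers A_E and b_E are the usual invariants of the valuative tree [FJ]. The next lemma is a geometric form of a classical fact about initial forms of Jacobian pairs (compare [M]).

**Lemma 5.** *We have δ_E ≥ 0. If δ_E > 0, then p_E q_W = q_E p_W for every neighbour W of E.*

*Proof.* The form dP/P ∧ dQ/Q has order δ_E − 1 along E. It has at most a simple pole there, with residue ± dlog(P^{q_E}/Q^{p_E})|_E. If δ_E > 0, the residue vanishes, so P^{q_E}/Q^{p_E} is a nonzero constant on E. Its order at the point E∩W is p_E q_W − q_E p_W. ∎

For a child W of V, we have

$$p_Vb_W-p_Wb_V=\sum_{E\in B_W}b_E\,(C\cdot E).\tag{4}$$

To see this, put F = Σ p_E E and H = Σ b_E E. Then F ∼ C, and H·E = 0 for E ≠ L. So the right side equals Σ_{E∈B_W}(b_E F·E − p_E H·E). All terms of this sum cancel except those from the edge VW. The same identity holds for q and C′.

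In particular, p_V > 0 whenever p_W > 0 or C meets B_W. So the support of F is a subtree containing L. Likewise, q_W > 0 implies q_V > 0.

**Lemma 6.** *Let δ_V = 0, and let W be a child of V. Then C+C′ meets the branch B_W in at most one point. If that point lies on E, then E has no children.*

*Proof.* Put m(V,W) = A_W b_V − A_V b_W. We first show, by induction on the blow-ups, that every edge satisfies

$$m(V,W)\le b_E\quad\text{for all }E\in B_W.\tag{5}$$

Blowing up a smooth boundary point on V creates a child W with (A_W,b_W) = (A_V+1, b_V). So m(V,W) = b_W. Blowing up a node V∩W inserts a curve with invariants (A_V+A_W, b_V+b_W), and both new edges inherit the value m(V,W). In either case, any other branch containing the new curve also contains an old curve whose b is no larger. This proves (5).

Adding the identities (4) for P and Q gives

$$\sum_{E\in B_W}b_E\,(C+C')\cdot E=m(V,W)+\delta_Vb_W-\delta_Wb_V\le m(V,W).$$

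By (5), there is at most one intersection point. If it lies on E, then b_E is minimal in B_W.

Such an E was not created by blowing up a node. If it had been, the farther of the two curves through that node would lie in B_W and have smaller b. So E had no children when it was created.

If E has a child in X, then a smooth boundary point of E was blown up later. That point lay on the strict transform of C+C′, so C+C′ meets a component beyond E. This would be a second intersection point in B_W. ∎

Call E *polar* if C·E > 0 and q_E > 0. The poles of Q on C are exactly the points where C meets polar curves. There is at least one, because the Jacobian condition makes Q nonconstant on every component of every affine fibre of P.

**Proposition 7.** *Let E be polar. Then C·E = 1 and E has no children. Moreover, there is a component V < E such that:*

(i) *a divides p_U for every U ≤ V;*

(ii) *in the branch at V that contains E, the curve E is the only dicritical of P.*

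*Proof.* Let L = V₀,…,V_s = E be the path to E. We have p_E = 0, and p_{V_j} > 0 for j < s by (4).

Suppose δ_{V_j} > 0 for all j < s. By Lemma 5, (p_E,q_E) is then proportional to (p_L,q_L) = (deg P, deg Q). This is impossible, because p_E = 0 < q_E.

So let V be the first V_j with δ = 0. Then V < E. By Lemma 5, (p_U,q_U) is proportional to (deg P, deg Q) for every U ≤ V, which gives (i). The other assertions follow from Lemma 6. ∎

Thus there are exactly ℓ polar curves E₁,…,E_ℓ, and they are sections of P: X → ℙ¹. In particular, C is connected.

**Lemma 8.** *Let Γ be the closure of an irreducible component of an affine fibre {P=λ}. Then Γ meets some Eᵢ at a smooth point of D. Near that point, P−λ and a local equation of Eᵢ form a coordinate system.*

*Proof.* Since Q is nonconstant on Γ, it takes the value ∞ at some point of Γ. This point lies on a component E with q_E > 0. Since P is finite at the point, p_E = 0.

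Let E′ be the first component with p = 0 on the path from L to E. It meets the support of F, so C·E′ > 0. It also has q_{E′} > 0, by (4) for Q. So E′ is polar and has no children, and hence E′ = E.

The only node of D on E is its intersection with its parent, where P = ∞. So our point is a smooth point of D. The last assertion holds because P restricts to an isomorphism E → ℙ¹. ∎

**Proof of Theorem C.** Each section Eᵢ has one point over λ, and the fibre is smooth there. By Lemma 8, the affine fibre has at most ℓ components.

Apply Lemma 1 to the dual tree of F. Put the number p_E on each node, and on each edge put the gcd of the numbers at its ends. The hypotheses hold for two reasons:

- Since F·E = 0, the coefficients of the neighbours of E add up to a multiple of p_E. So no node has exactly one exit.
- The parent of each Eᵢ has coefficient F·Eᵢ = 1. So 𝒯_k ≠ 𝒯 for k ≥ 2.

By (3), the left side of (2) equals 2g.

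Let k ≥ 2 divide a, and let S be the component of 𝒯_k containing L. For each i, S contains the component V that Proposition 7 attaches to Eᵢ. It does not contain the parent of Eᵢ. So the path between these two leaves S through an exit.

By (ii), Eᵢ is the only dicritical beyond that exit. Different i therefore give different exits, and ex(S) ≥ ℓ. All terms on the right of (2) are nonnegative, so

$$2g\ \ge \sum_{k\mid a,\ k\ge2}\varphi(k)(\ell-2)=(a-1)(\ell-2).\qquad∎$$

## 6. Proof of Theorem B

### 6.1. The case where P is rational

If deg P = 1, the result is immediate. Assume deg P ≥ 2.

Suppose deg Q = j·deg P for an integer j. The leading forms of P and Q have zero Jacobian, so deg(Q − cPʲ) < deg Q for some constant c. Replacing Q by Q − cPʲ changes neither the Jacobian nor invertibility. After finitely many such steps, deg P does not divide deg Q. Then a ≥ 2, and Theorem C gives **ℓ ≤ 2**.

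The generic fibre of P is a projective line over ℂ(P), and the sections Eᵢ are rational points on it. Choose T with ℂ(x,y) = ℂ(P,T), having its pole at E₁ and, if ℓ = 2, its zero at E₂. Put

$$\eta=dT\quad(\ell=1),\qquad \eta=dT/T\quad(\ell=2).$$

Define R ∈ ℂ(x,y)\* by dP∧η = Rω. Equivalently,

$$\eta=R\,dQ\quad\text{on the generic fibre.}\tag{6}$$

On the generic fibre, η has no zeros or poles away from the Eᵢ. Also, ω has none in ℂ². So the zeros and poles of R in ℂ² lie along components of fibres of P.

**Case ℓ = 1.** Every fibre of P is irreducible by Theorem C, and reduced by the Jacobian condition. Hence R ∈ ℂ(P). By (6), Q − T/R lies in ℂ(P), so ℂ(P,Q) = ℂ(x,y). A birational Keller map is an automorphism, by Keller's theorem [BCW, Theorem 2.1].

**Case ℓ = 2.** Let Γ be the closure of any component of an affine fibre {P=λ}. At the point given by Lemma 8, take coordinates τ = P−λ and w, with Γ = {τ=0} and Eᵢ = {w=0}.

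The horizontal part of the divisor of T is E₂ − E₁. So near this point

$$T=w^{\pm1}\tau^jU,$$

with j ∈ ℤ and U a unit. The factor τʲ disappears on wedging with dP = dτ:

$$dP\wedge\frac{dT}{T}=\Bigl(\pm1+w\,\frac{\partial_wU}{U}\Bigr)\,d\tau\wedge\frac{dw}{w}.$$

This form has order zero along Γ. Since Γ was arbitrary, R has no zeros or poles in ℂ², so it is a nonzero constant.

By (6), dT/T is then exact on the generic fibre. But it has residue 1 at T = 0. This contradiction excludes ℓ = 2 and proves the first assertion.

### 6.2. Rational polynomials in ℂ[P,Q]

Suppose that (P,Q) is not invertible and that f = Φ(P,Q) is rational. The general fibre of Φ is dominated by that of f, so Φ is rational too.

Compose the map with an automorphism of the target. By Russell's theorem, we may assume that Φ is a coordinate or is standard. The first possibility contradicts §6.1. So Φ is standard, of bidegree (m,n) say.

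Let π: Y → ℂ² be the normalization of the target in ℂ(x,y), and let e be its degree. The branch curve of π lies in the set of non-proper values of (P,Q). By a theorem of Chau ([C1, Theorem 4.4], restated as [C2, Theorem 3]), each component of that set has a polynomial parametrization (ξ(t),ζ(t)) with deg ξ / deg ζ = deg P / deg Q. In particular, ξ and ζ are both nonconstant.

Choose birational parametrizations (ξ_j,ζ_j) of the components of the branch curve. Let e − r_j be the number of points of Y over a general point of the j-th component. For a nonconstant polynomial Ψ on the target, the total ramification of π over a general affine fibre of Ψ is

$$\rho(\Psi)=\sum_j r_j\deg\Psi(\xi_j,\zeta_j).$$

Let Ψ₁ and Ψ₂ be the two coordinates of the target. By §6.1, the general fibres of P and Q both have positive genus. Each covers a line with degree e, and the ramification over the point at infinity of that line is at most e−1. Riemann–Hurwitz gives ρ(Ψᵢ) ≥ e+1 for i = 1,2.

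Since Φ is standard, deg Φ(ξ_j,ζ_j) = m deg ξ_j + n deg ζ_j. Hence

$$\rho(\Phi)=m\,\rho(\Psi_1)+n\,\rho(\Psi_2)\ge 2e+2.$$

But the general fibres of f and Φ are rational curves, and a map of degree e between rational curves has total ramification 2e−2. This contradiction proves Theorem B. ∎

## References

[AC] N. A'Campo, *La fonction zêta d'une monodromie*, Comment. Math. Helv. 50 (1975).

[As] A. Assi, *The plane Jacobian conjecture for rational curves*, arXiv:1807.03991.

[BCW] H. Bass, E. Connell, D. Wright, *The Jacobian conjecture: reduction of degree and formal expansion of the inverse*, Bull. Amer. Math. Soc. 7 (1982).

[C1] Nguyen Van Chau, *Non-zero constant Jacobian polynomial maps of ℂ²*, Ann. Polon. Math. 71 (1999).

[C2] Nguyen Van Chau, *Plane Jacobian conjecture for rational polynomials*, arXiv:0804.3172.

[CD1] P. Cassou-Noguès, D. Daigle, *Rational polynomials of simple type: a combinatorial proof*, arXiv:1611.08045.

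[CD2] P. Cassou-Noguès, D. Daigle, *Structure of the Newton tree at infinity of a polynomial in two variables*, arXiv:1809.02462.

[CD3] P. Cassou-Noguès, D. Daigle, *Very good and very bad field generators*, arXiv:1308.0154.

[E] A. van den Essen, *An elementary way to find a counterexample to the Jacobian Conjecture*, arXiv:2609.17795.

[FJ] C. Favre, M. Jonsson, *The Valuative Tree*, Lecture Notes in Math. 1853, Springer, 2004.

[K] S. Kaliman, *Rational polynomials with a ℂ\*-fiber*, Pacific J. Math. 174 (1996).

[L] Lê Dũng Tráng, *Simple rational polynomials and the Jacobian conjecture*, Publ. RIMS 44 (2008), 641–659.

[M] T. T. Moh, *On the Jacobian conjecture and the configurations of roots*, J. Reine Angew. Math. 340 (1983).

[MS] M. Miyanishi, T. Sugie, *Generically rational polynomials*, Osaka J. Math. 17 (1980).

[NN1] W. Neumann, P. Norbury, *Nontrivial rational polynomials in two variables have reducible fibres*, Bull. Austral. Math. Soc. 58 (1998), 501–503.

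[NN2] W. Neumann, P. Norbury, *Rational polynomials of simple type*, Pacific J. Math. 204 (2002).

[R1] P. Russell, *Field generators in two variables*, J. Math. Kyoto Univ. 15 (1975).

[R2] P. Russell, *Good and bad field generators*, J. Math. Kyoto Univ. 17 (1977).

[Ra] M. Razar, *Polynomial maps with constant Jacobian*, Israel J. Math. 32 (1979).

[S] I. Sasao, *Generically rational polynomials of quasi-simple type*, J. Algebra 298 (2006).
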